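\documentclass[a4paper,11pt]{article}
\usepackage{mathtools,amssymb,amsthm,booktabs}
\usepackage[margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}
\title{Rigidity in high dimension and the super-exponential growth of Euler characteristics of compact ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every compact complex hyperbolic manifold $X$ of dimension $n$ satisfies $|\chi(X)|\ge n^{cn}$ for an absolute constant $c>0$.
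No arithmeticity is assumed.
The proof rests on two rigidity theorems for equivariant holomorphic maps from a ball of large dimension to the bounded symmetric domain of $\mathrm{PU}(p,q)$.
For small $p$ and moderate $q$, the normalized Toledo invariant is close to an integer.
For large $p$ and $p+q=n+1$, it is far below the Milnor--Wood bound.
Applied to a Galois conjugate of a nonarithmetic lattice, these theorems produce a positive Chern number which is super-exponentially small relative to $|\chi(X)|$.
\end{abstract}

\section{Introduction}
Let $n\ge2$, let $\Gamma\subset\mathrm{PU}(1,n)$ be a torsion-free cocompact lattice, and put
\[
 X=\B^n/\Gamma,\qquad N=n+1,\qquad L=c_1(K_X)/N .
\]
Hirzebruch proportionality gives
\begin{equation}\label{eq:prop}
 c(T_X)=(1-L)^N,\qquad |\chi(X)|=NL^n,\qquad L^n=|\chi(\mathcal O_X)|\in\mathbb Z_{>0}.
\end{equation}

\begin{theorem}\label{thm:main}
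There is an absolute constant $c>0$ such that, for every $n\ge2$ and every torsion-free cocompact lattice $\Gamma\subset\mathrm{PU}(1,n)$,
\[
 |\chi(\B^n/\Gamma)|\ge n^{cn}.
\]
\end{theorem}

Together with Wang's finiteness theorem \cite{Wang}, this shows that for each $A>1$ only finitely many compact complex hyperbolic manifolds, over all dimensions $n\ge2$, have total Betti number at most $A^n$.
In large dimension, therefore, none has the Betti numbers of a projective space or of a smooth GIT quotient of points on $\mathbb P^1$.

Nakano and Matsukawa \cite{NM} prove that, from dimension six on, these varieties are not Baily--Borel compactifications of arithmetic ball quotients.
They allow torsion and use the algebraic structure of the variety.
Theorem~\ref{thm:main} excludes torsion, but needs neither arithmeticity nor any information beyond the Euler characteristic; neither result contains the other.

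For arithmetic lattices, super-exponential growth follows from the volume formula of Prasad and the estimates of Borel--Prasad \cite{Prasad,BP}.
See \cite{ES} for the minimal nonuniform arithmetic lattices and \cite{PY} for arithmetic fake projective spaces.
Whether such growth persists without arithmeticity is a basic problem in rank one; \cite{BelICM} surveys the real hyperbolic case.
For arbitrary compact complex hyperbolic manifolds, the best bound that we know in the literature is the bound $|\chi(X)|\ge n+1$ from~\eqref{eq:prop}; see also \cite{HP,AW}.

To state the rigidity theorems, put
\[
 D_{p,q}=\{Z\in\Hom(\C^p,\C^q):\|Z\|_\op<1\},\qquad 1\le p\le q.
\]
Let $f:\B^n\to D_{p,q}$ be holomorphic and equivariant for a homomorphism $\Gamma\to\mathrm{PU}(p,q)$.
The graph of $f(z)$ defines a bundle $E$ of rank $p$ on $\B^n$, whose Chern forms descend to $X$.
The normalized Toledo invariant is
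\[
 \lambda=\frac{c_1(E)\cdot L^{n-1}}{L^n}\in[0,p].
\]
The upper bound is the Milnor--Wood inequality \cite{BI}, and the maximal case is classified in \cite{KM}.

\begin{theorem}\label{thm:small}
There is an absolute constant $C$ such that
\[
 \operatorname{dist}(\lambda,\mathbb Z)\le Cp^Cq^{1/4}n^{-3/8}.
\]
\end{theorem}

\begin{theorem}\label{thm:large}
There are absolute constants $C,c>0$ such that, if $p+q=n+1$, then
\[
 \lambda\le C\min\{\,p^{1/2}(\log n)^8,\ n^{1/2-c}\,\}.
\]
\end{theorem}

For example, an equivariant holomorphic map $\B^n\to\B^q$ with $q=o(n^{3/2})$ has $\lambda=o(1)$ or $\lambda=1-o(1)$, uniformly in the lattice.
For branched coverings of curves, in contrast, the values of $\lambda$ are dense in $[0,1]$.
The gap phenomena of Eyssidieux--Mok \cite{EM} concern maps that are nearly totally geodesic; no such hypothesis is made here.

We do not prove that lattices in high dimension are arithmetic, and we do not treat lattices with torsion.
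The constant in Theorem~\ref{thm:main} is small.
It does not give growth of the Riemannian volume, which equals $\pi^n|\chi(X)|/(n+1)!$ in holomorphic sectional curvature $-4$.

Several ideas come from earlier work.
Klingler \cite{Klingler} played Galois conjugates against Chern numbers for fake projective planes.
Baldi--Ullmo \cite{BU} applied Ax--Schanuel theorems to nonarithmetic ball quotients, and the use of such theorems to produce intersections of the expected dimension appears in \cite{EtS}.
Evaluating one quartic integral in two ways is the principle of the geometric bootstrap \cite{BH,KMP}.
The entropy argument in Appendix~\ref{app} is of the kind used in \cite{BrH}.

The following table summarizes the proof for a nonarithmetic lattice, which has a Galois conjugate of indefinite signature $(p,q)$.
The constant $\eta>0$ is absolute.
\begin{center}\small
\begin{tabular}{@{}p{.13\linewidth}p{.81\linewidth}@{}}
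\toprule
Range & Main steps\\
\midrule
All $p$ & Proposition~\ref{prop:conj} gives a map to $D_{p,q}$ with many Chern numbers at least $1/N$.\\
$p\le n^\eta$ & Proposition~\ref{prop:gap} makes a class of codimension two small; Lemma~\ref{lem:KT} makes its high powers super-exponentially small.\\
$p>n^\eta$ & Proposition~\ref{prop:identity} and Appendix~\ref{app} bound $c_1(E)$; the expansion of a power of $c_1(E)$ into Schur classes has a super-exponentially large coefficient.\\
\bottomrule
\end{tabular}
\end{center}

\section{Equivariant maps, Galois conjugates, and Chern numbers}\label{sec:setup}

We write $|\cdot|$ and $(\cdot,\cdot)$ for the Hilbert--Schmidt norm and inner product, summed over all free indices, and $\av{\cdot}$ for the average over $X$.
The symbols $\lesssim,\gtrsim$ involve absolute constants.
A form of type $(m,m)$ is called nonnegative if it is pointwise a sum of forms $i^{m^2}\alpha\wedge\bar\alpha$ with $\alpha$ of type $(m,0)$.
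Products and pullbacks of nonnegative forms are nonnegative.

\subsection{Curvature and Schur forms}

Let $\omega=-i\partial\bar\partial\log(1-|z|^2)$, so that $[\omega]=2\pi L$.
Indices refer to a coframe in which $\omega=i\sum dz_k\wedge d\bar z_k$.
Let $f:\B^n\to D_{p,q}$ be equivariant and holomorphic, and put $F=\C^{p+q}/E$.
The form of signature $(p,q)$ gives definite metrics on $E$ and $F$.
The bundles $\End E$, $\End F$, and $\Hom(E,F)$ descend to $X$, and $df$ is a holomorphic form $\theta=\sum\theta_kdz_k$ with values in $\Hom(E,F)$.
For the Chern connections, $[\nabla_k,\nabla_{\bar l}]$ acts by
\begin{equation}\label{eq:curv}
 \theta_l^*\theta_k\ \text{ on }E,\qquad
 -\theta_k\theta_l^*\ \text{ on }F,\qquad
 \alpha_j\mapsto\delta_{kl}\alpha_j+\delta_{jl}\alpha_k\ \text{ on }\Omega^1_X .
\end{equation}
The symbol $\nabla$ denotes the derivative of type $(1,0)$.
The tensors $T_{kl}=\nabla_k\theta_l$ and $S_{klm}=\nabla_mT_{kl}$ are symmetric.
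Since $\nabla_{\bar m}\theta=0$, formula~\eqref{eq:curv} gives
\begin{equation}\label{eq:U}
 U_{kl\bar m}:=\nabla_{\bar m}T_{kl}
 =\theta_k\theta_m^*\theta_l+\theta_l\theta_m^*\theta_k-\delta_{km}\theta_l-\delta_{lm}\theta_k .
\end{equation}
Put
\[
 R_E=\sum_k\theta_k^*\theta_k,\quad R_F=\sum_k\theta_k\theta_k^*,\quad
 e=|\theta|^2,\quad \beta=i\sum_{k,l}\tr(\theta_l^*\theta_k)\,dz_k\wedge d\bar z_l .
\]
Then $[\beta]=2\pi c_1(E)$ and $\lambda=\av e/n$.

Move a given point and its image to the origins.
There $\theta,T,S$ are the first three ordinary derivatives of $f$.
Cauchy's estimates and polarization give, for unit vectors,
\begin{equation}\label{eq:cauchy}
 \|\theta(\xi)\|_\op\le1,\qquad \|T(\xi,\xi')\|_\op\le2,\qquad \|S(\xi,\xi',\xi'')\|_\op\lesssim1 .
\end{equation}
Thus $\xi\mapsto\theta(\xi)v$ is a contraction for each unit vector $v\in E$, and
\begin{equation}\label{eq:schwarz}
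 R_E\le n,\qquad R_F\le\min(p,n),\qquad 0\le\beta\le p\,\omega .
\end{equation}

For a partition $\kappa$ of $m$, let $d_\kappa$ be the number of standard tableaux of shape $\kappa$, and let $s_\kappa(E)$ be the Schur form, with the convention $s_{(1,1)}=c_2$.
The positivity in the next lemma goes back to Griffiths \cite{Griffiths}.

\begin{lemma}\label{lem:schur}
Every form $s_\kappa(E)$ is nonnegative.
Let $\kappa=(b^a)$ be the rectangle with $a$ rows and $b$ columns.
Suppose that at a point there are a subspace $E_0\subset E$ of dimension $a$ and a quotient $F_0$ of $F$ of dimension $b$ such that $\theta:T_X\to\Hom(E_0,F_0)$ is surjective.
Then $s_\kappa(E)\ne0$ at that point.
\end{lemma}
\begin{proof}
Let $P_\kappa$ be the isotypic projector of $E^{\otimes m}$, so that $d_\kappa s_\kappa(A)=\tr(P_\kappa A^{\otimes m})$.
Substitute the curvature~\eqref{eq:curv}.
Then $s_\kappa(E)$ is a positive multiple of $\sum i^{m^2}\alpha\wedge\bar\alpha$, where $\alpha$ runs over the pullbacks by $\theta$ of an orthonormal basis of the $\kappa$-isotypic part of $\bigwedge^m(E\otimes F^*)$ for $\mathrm{GL}(E)$.
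For $\kappa=(b^a)$, this part contains the highest weight line $\det(E_0\otimes F_0^*)$, whose pullback is nonzero by hypothesis.
\end{proof}

\subsection{The map associated with a nonarithmetic lattice}

We use the Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite[Theorem~A]{BCFN} in the following form.
Let $G$ be a semisimple complex group, and let $\mathcal P$ be a flat principal $G$-bundle with Zariski dense monodromy on a smooth projective variety.
Let $W\subset\mathcal P$ be an irreducible algebraic subvariety, and let $\mathcal V$ be an irreducible analytic subset of its intersection with a horizontal leaf.
If $\dim W<\dim\mathcal V+\dim G$, then the projection of $\mathcal V$ lies in an irreducible subvariety whose smooth locus has monodromy that is not Zariski dense.
The connection is regular, so the differential Galois groups in that reference are the Zariski closures of the monodromy groups.

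\begin{proposition}\label{prop:conj}
If $\Gamma$ is nonarithmetic, there is an equivariant holomorphic map $f:\B^n\to D_{p,q}$, with $1\le p\le q$ and $p+q=N$, which has the following properties.
\begin{enumerate}
\item The integral over $X$ of any polynomial with integer coefficients in $L$ and the $c_j(E)$ belongs to $N^{-1}\mathbb Z$.
\item If $1\le a\le p$, $1\le b\le q$, and $ab\le n$, then $s_{(b^a)}(E)\cdot L^{n-ab}>0$.
\item If $p=1$, then $\beta$ and $\omega-\beta$ are both positive definite at some point.
\end{enumerate}
Moreover, $E$ and $F$ descend to a finite unramified cover $X'$ of $X$.
\end{proposition}
\begin{proof}
Let $\iota:\widetilde\Gamma\subset\mathrm{SU}(1,n)$ be the inverse image of $\Gamma$.
Choose a torsion-free normal subgroup $\Gamma'\subset\widetilde\Gamma$ of finite index, and put $X'=\B^n/\Gamma'$.
By \cite[Theorem~1.3]{BFMS}, the adjoint trace field is totally real, and a nonarithmetic lattice has an unbounded conjugate at some nonidentity real embedding of this field.
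Extend that embedding to an automorphism $\sigma$ of $\C$ and put $\rho=\sigma\circ\iota$.
This representation on $V=\C^N$ is faithful, Zariski dense in $\mathrm{SL}_N$, and not unitary.
Its restriction to $\Gamma'$ is locally rigid because that of $\iota$ is.
It therefore underlies a polarized complex variation of Hodge structure on $X'$ \cite[Lemma~4.5]{Simpson}.
On an irreducible local system, such a variation is unique up to a shift and a rescaling of the polarization.
Hence the Hodge filtration and the polarization are preserved by all of $\widetilde\Gamma$.
Let $E\ne V$ be the smallest nonzero step of the filtration, let $p$ be its rank, and put
\[
 \Phi:\B^n\longrightarrow Y=\mathbb P^n\times\mathrm{Gr}(p,V),\qquad \Phi(z)=(z,E_z).
\]

The image of $\Gamma'$ under $(\iota,\rho)$ is Zariski dense in $G=\mathrm{SL}_N\times\mathrm{SL}_N$.
Otherwise, by Goursat's lemma, $\sigma$ would fix the adjoint traces of a subgroup of finite index, and these generate the adjoint trace field.

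We claim that the monodromy remains Zariski dense on every irreducible subvariety of positive dimension through a very general point of $X'$.
Resolutions of the subvarieties of $X'$ can be arranged as the connected fibers of countably many smooth projective families over smooth connected bases.
Choose the point outside the images of those total spaces that do not dominate $X'$.
For a dominating family, the fundamental group of the total space has image of finite index in $\Gamma'$, and normalizes the image $\Delta$ of the fundamental group of a fiber.
So the Zariski closure of $\Delta$ is normal in $G$.
The group $\Delta$ is infinite, because the ball contains no compact subvariety of positive dimension.
Since $\iota$ and $\rho$ are faithful, its closure is $G$.

Now apply the Ax--Schanuel theorem to the flat $G$-bundle on $X'$.
The map $\Phi$ is the restriction to a leaf of an algebraic $G$-equivariant map from this bundle to $Y$.
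Taking inverse images of subvarieties of $Y$, we obtain
\begin{equation}\label{eq:AS}
 \dim_z\Phi^{-1}(\Omega)\le\max(n-m,0)
\end{equation}
for very general $z$ and every irreducible locally closed subvariety $\Omega\subset Y$ of codimension $m$.
Suppose that $\Omega$ is smooth and $m\le n$.
The manifold $\{(z,g):\Phi(z)\in g\Omega\}$ has dimension $n-m+\dim G$, and by~\eqref{eq:AS} its projection to $G$ has a fiber of local dimension $n-m$.
This projection is therefore a submersion somewhere.
In other words, $\Phi$ meets some translate of $\Omega$ transversely at some point.

First let $\Omega$ be defined by the condition that $E$ contain a fixed nonzero vector.
Its codimension is $N-p\le n$.
Transversality says that, at some point, the derivatives of one local section of $E$ span $V/E$.
By Griffiths transversality, the next step of the Hodge filtration is $V$.
Thus the period map takes values in $D_{p,q}$, where $q=N-p$.
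Replacing $\rho$ by its dual, which is its complex conjugate, we may assume that $p\le q$.

Next fix $V_0\subset V$ of dimension $q+a-b$, and let $\Omega$ be defined by $\dim(E\cap V_0)=a$.
Its normal space is $\Hom(E\cap V_0,V/(E+V_0))$, of dimension $ab$.
Transversality and Lemma~\ref{lem:schur} give (2).

If $p=1$, then (2) with $b=n$ shows that $\beta$ is definite on a dense open set.
If $\omega-\beta$ is degenerate at $z$, the equality case of the Schwarz lemma makes $f$ projectively linear on a disk through $z$.
The image of this disk under $\Phi$ lies in an algebraic curve.
By~\eqref{eq:AS}, the point $z$ is not very general, which proves (3).

Finally, the center of $\widetilde\Gamma$ consists of the $N$th roots of unity, and $\rho(\zeta)=\zeta^t$ for some integer $t$.
Let $\mathcal L$ be the tautological line bundle of $\B^n$, whose Chern form represents $L$.
Then $E'=E\otimes\mathcal L^{-t}$ descends to $X$.
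Each $c_j(E)$ is an integer polynomial in $L$ and the Chern classes of $E'$.
By~\eqref{eq:prop}, the class $N(-L)^j$ is the $j$th power sum of the Chern roots of $T_X$ for $j\ge1$, so it is integral.
This proves (1).
\end{proof}

\section{Small signature}\label{sec:small}

In this section, $f:\B^n\to D_{p,q}$ is any equivariant holomorphic map.
The notation $O(u)$ denotes a quantity of norm at most $Cp^Cu$, with $C$ absolute.
We write $\|Y\|^2=\av{|Y|^2}$ and $r=R_E/n$, so that $0\le r\le1$.

\subsection{One integral evaluated in two ways}

\begin{proposition}\label{prop:gap}
We have $\av{\tr r^2(1-r)}=O(q^{1/2}n^{-3/4})$.
\end{proposition}

\begin{proof}
Put
\[
 B=\sum_{k,l}T_{kl}T_{kl}^*,\qquad P=\sum_{k,l}T_{kl}R_ET_{kl}^*,
\]
and define three tensors with values in $\End E$ by
\[
 G_{ij,l}=T_{ij}^*\theta_l,\qquad H_{ij,kl}=T_{ij}^*T_{kl},\qquad I_{ij,klm}=T_{ij}^*S_{klm}.
\]
We shall bound $\|I\|^2$ from below by differentiating $H$, and from above by differentiating $B$.

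We first record pointwise estimates.
For fixed $k$ and a unit vector $v\in E$, the map $\xi\mapsto\sum_l\xi_lT_{kl}v$ has norm at most $2$.
Hence $B\le4pn$.
From \eqref{eq:U}--\eqref{eq:schwarz} we get
\[
 |T|,\ |U|,\ |G|=O(n),\qquad |S|,\ |H|=O(n^{3/2}),\qquad |I|=O(n^2).
\]
For $U$ we used $\sum|\theta_k\theta_m^*\theta_l|^2\le\|R_E\|_\op\|R_F\|_\op\,e$.
We also have
\begin{equation}\label{eq:traces}
 |\nabla R_E|,\ |\nabla R_F|=O(n),\qquad \sum_{j,l}\Bigl|\sum_kT_{kj}^*T_{kl}\Bigr|^2=O(n^3).
\end{equation}
Indeed, each of the $p^2$ matrix entries of $\nabla_kR_E=\sum_l\theta_l^*T_{kl}$ is a linear form of norm at most $2n$, by~\eqref{eq:cauchy}.
The formula $\nabla_kR_F=\sum_lT_{kl}\theta_l^*$ gives $|\nabla R_F|^2\le p|T|^2$.
For fixed $k$, each matrix entry of $T_{kj}^*T_{kl}$ defines an $n\times n$ matrix in $(j,l)$ of operator norm at most $4$, which gives the last estimate.

For a form $Y=\sum Y_kdz_k$ with values in a Hermitian bundle of curvature $\Theta$, put $\operatorname{div}Y=\sum_k\nabla_{\bar k}Y_k$.
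Two integrations by parts and~\eqref{eq:curv} give
\begin{equation}\label{eq:bochner}
 \sum_{k,m}\av{(\nabla_mY_k,\nabla_kY_m)}
 =\|\operatorname{div}Y\|^2+(n+1)\|Y\|^2+\sum_{k,m}\av{(\Theta_{m\bar k}Y_k,Y_m)} .
\end{equation}
Apply this to $G$ and $H$, using one of the indices after the comma as the form index.
In the last term, the factor $\End E$ contributes $O(|Y|^2)$, because each matrix entry of $\theta_k^*\theta_m$ defines a contraction in $(k,m)$.
The second holomorphic index of $H$ contributes $2|H|^2$.
Each of the conjugate indices $i,j$ contributes $-|Y|^2-|Y'|^2$, where $Y'$ is the contraction of that index with the form index.
These contractions are estimated in~\eqref{eq:traces}.
The last term of~\eqref{eq:bochner} is therefore $O(n^2)$ for $G$ and $O(n^3)$ for $H$.

Next,
\[
 \nabla_kG_{ij,l}=H_{ij,kl}+U_{ij\bar k}^*\theta_l,\qquad
 \nabla_mH_{ij,kl}=I_{ij,klm}+U_{ij\bar m}^*T_{kl}.
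\]
The terms containing $U$ have norms $O(n)$ and $O(n^{3/2})$, because $R_F\le p$ and $B\le4pn$.
The tensors $H$ and $I$ are symmetric in the indices after the comma.
Thus~\eqref{eq:bochner} gives
\[
 \|H\|^2\ge n\|G\|^2-O(n^{5/2}),\qquad
 \|I\|^2\ge\|\operatorname{div}H\|^2+n\|H\|^2-O(n^{7/2}).
\]
Also $\av{(\operatorname{div}H,G)}=-\av{(H,\nabla G)}=-\|H\|^2+O(n^{5/2})$.
Expanding $\|\operatorname{div}H+nG\|^2\ge0$, we obtain
\[
 \|\operatorname{div}H\|^2\ge2n\|H\|^2-n^2\|G\|^2-O(n^{7/2})\ge n\|H\|^2-O(n^{7/2}).
\]
Since $|H|^2=\tr B^2$, it follows that
\begin{equation}\label{eq:lower}
 \|I\|^2\ge2n\av{\tr B^2}-O(n^{7/2}).
\end{equation}

For the upper bound, write $|I|^2=\sum\tr(BS_{klm}\nabla_{\bar m}T_{kl}^*)$ and put $W_m=\sum_{k,l}S_{klm}T_{kl}^*$.
Integration by parts gives
\[
 \|I\|^2=-\sum_m\av{\tr((\nabla_{\bar m}B)W_m)}-\sum_{k,l,m}\av{\tr(B(\nabla_{\bar m}S_{klm})T_{kl}^*)} .
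\]
We have $\nabla_{\bar m}B=W_m^*+\sum U_{kl\bar m}T_{kl}^*$, and the second summand has norm $O(n^{3/2})$.
The real part of the first term is thus at most $\av{-|W|^2+O(n^{3/2})|W|}\le O(n^3)$.
For the second term, \eqref{eq:curv} and~\eqref{eq:U} give
\begin{align*}
 \sum_m\nabla_{\bar m}S_{klm}={}&-(2n+4)T_{kl}+R_FT_{kl}+T_{kl}R_E\\
 &+(\nabla_kR_F)\theta_l+(\nabla_lR_F)\theta_k+\theta_k\nabla_lR_E+\theta_l\nabla_kR_E .
\end{align*}
By \eqref{eq:schwarz} and~\eqref{eq:traces}, this tensor is $-2nT+TR_E+O(n^{3/2})$.
Since $|BT|=O(n^2)$,
\begin{equation}\label{eq:upper}
 \|I\|^2\le2n\av{\tr B^2}-\av{\tr BP}+O(n^{7/2}).
\end{equation}

Comparison of \eqref{eq:lower} and~\eqref{eq:upper} gives $\av{\tr BP}=O(n^{7/2})$.
Now $0\le P\le nB$, and $F$ has rank $q$.
Hence $(\tr P)^2\le q\tr P^2\le qn\tr BP$, and
\[
 \av{\tr P}=O(q^{1/2}n^{9/4}).
\]
Finally, integrate $\tr P=\sum\tr(R_E(\nabla_{\bar k}\theta_l^*)T_{kl})$ by parts.
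Using $\sum_kU_{kl\bar k}=R_F\theta_l+\theta_lR_E-(n+1)\theta_l$, we get
\begin{align*}
 \av{\tr P}&=-\|\nabla R_E\|^2+\Bigl\langle(n+1)\tr R_E^2-\tr R_E^3-\sum_l\tr(R_E\theta_l^*R_F\theta_l)\Bigr\rangle\\
 &=n^3\av{\tr r^2(1-r)}+O(n^2).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We have $n(n-1)\beta^2\wedge\omega^{n-2}=(e^2-|\beta|^2)\omega^n$.
The Hodge index theorem therefore gives $\av{e^2}-\av e^2\le\av{|\beta|^2}\le p^2n$.
Thus $\tr r=e/n$ has mean $\lambda$ and variance at most $p^2/n$.
For $0\le u\le1$ we have $\min(u,1-u)^2\le2u^2(1-u)$, so
\[
 \operatorname{dist}(\tr r,\mathbb Z)^2\le2p\tr r^2(1-r).
\]
Average and apply Proposition~\ref{prop:gap}.
\end{proof}

\subsection{A small class of codimension two}

Define a closed form of type $(2,2)$ by
\[
 \gamma=\beta\wedge(\omega-\beta)\quad(p=1),\qquad \gamma=4\pi^2c_2(E)\quad(p\ge2),
\]
and put
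\[
 u_j=\int_X\gamma^j\wedge\omega^{n-2j}\Big/\int_X\omega^n .
\]
Since $c_1^2=s_{(1,1)}+s_{(2)}$, Lemma~\ref{lem:schur} and~\eqref{eq:schwarz} give $0\le\gamma\le p^2\omega^2$.

\begin{lemma}\label{lem:u1}
If $q\le n$, then $u_1=O(n^{-1/8})$.
\end{lemma}
\begin{proof}
For $p=1$ we have $u_1\le2\av{r(1-r)}\le2\av{r^2(1-r)}^{1/2}$, and Proposition~\ref{prop:gap} applies.

Let $p\ge2$, and let $r_1\ge r_2\ge\cdots$ be the eigenvalues of $r$, with orthonormal eigenvectors $v_a$.
We claim that $r_2\le3/4$ everywhere.
Write $r_2=1-\epsilon$ and $A_a\xi=\theta(\xi)v_a$.
For $|\zeta|=1$, the maps $(A_1\pm\zeta A_2)/\sqrt2$ are contractions, so
\[
 \pm(\zeta A_1^*A_2+\bar\zeta A_2^*A_1)\le D:=2-A_1^*A_1-A_2^*A_2 .
\]
The left side consequently has Hilbert--Schmidt norm at most $|D|$, and $|D|^2\le2\tr D\le4\epsilon n$.
Taking $\zeta=1,i$ gives $|A_1^*A_2|^2\le2\epsilon n$.
On the other hand, $\tr((1-A_1A_1^*)(1-A_2A_2^*))\ge0$ gives
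\[
 |A_1^*A_2|^2\ge|A_1|^2+|A_2|^2-q\ge(1-2\epsilon)n .
\]
Thus $\epsilon\ge1/4$, as claimed.
Proposition~\ref{prop:gap} now gives $\av{r_2^2}=O(n^{-1/4})$.
Expanding $c_2(E)$ in the basis $v_a$, we find
\[
 n(n-1)\frac{\gamma\wedge\omega^{n-2}}{\omega^n}
 =\sum_{a<b}\bigl(n^2r_ar_b-|A_aA_b^*|^2+|A_a^*A_b|^2\bigr)\le p^2(n^2r_2+n).\qedhere
\]
\end{proof}

The next lemma is a substitute in codimension two for the Khovanskii--Teissier inequalities.

\begin{lemma}\label{lem:KT}
Let $f$ be as in Proposition~\ref{prop:conj}.
For $1\le j\le n/4$,
\[
 0<u_j\le(u_1+2p^2/n)^j .
\]
\end{lemma}
\begin{proof}
For $p=1$, positivity follows from Proposition~\ref{prop:conj}(3).
For $p\ge2$, Pieri's rule writes $c_2^j$ as a nonnegative combination of Schur classes containing $s_{(j,j)}$, so it follows from Proposition~\ref{prop:conj}(2).

Let $(Z,\varpi)$ be a compact connected K\"ahler manifold of dimension $k\ge4$, and let $\alpha$ be a closed form of type $(2,2)$ with $0\le\alpha\le p^2\varpi^2$.
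We claim that
\begin{equation}\label{eq:HR}
 \int_Z\alpha^2\varpi^{k-4}\le\frac{(\int_Z\alpha\varpi^{k-2})^2}{\int_Z\varpi^k}+\frac{2p^2}{(k-2)(k-3)}\int_Z\alpha\varpi^{k-2}.
\end{equation}
Write the harmonic part of $\alpha$ as $\alpha_0\varpi^2+\alpha_1\varpi+\alpha_2$, with $\alpha_i$ primitive of type $(i,i)$.
The three summands are orthogonal for both the intersection form and the $L^2$ product.
The first gives the first term of~\eqref{eq:HR}.
By the Hodge--Riemann relations, the second gives a nonpositive contribution, and the third gives
\[
 \frac{(k-4)!}{k!}\int_Z|\alpha_2|^2\varpi^k\le\frac{(k-4)!}{k!}\int_Z|\alpha|^2\varpi^k .
\]
As a Hermitian form on $\bigwedge^2T_Z$, the form $\alpha$ has eigenvalues in $[0,2p^2]$.
Hence $|\alpha|^2\le2p^2\tr\alpha$, while $(\tr\alpha)\varpi^k=k(k-1)\alpha\varpi^{k-2}$.
This proves~\eqref{eq:HR}.

The numbers $u_j$ may be computed on $X'$.
For $j\ge1$, the class $[\gamma]^{j-1}$ is a positive multiple of the pushforward of a product of nef rational divisor classes on a smooth projective variety $Y\to X'$.
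For $p=1$, take $Y=X'$ and the classes $c_1(E)$ and $L-c_1(E)$.
For $p\ge2$, the bundle $F^*$ is nef by~\eqref{eq:curv}, and $c(E)c(F)=1$.
So $c_2(E)$ is the pushforward of $c_1(\mathcal O(1))^{q+1}$ from the bundle $\mathbb P(F^*)$ of quotient lines, and we take for $Y$ the fiber product of $j-1$ copies of this bundle.

Add a small rational multiple of an ample class to each nef class.
By Bertini's theorem, a multiple of their product is represented by a smooth connected subvariety $Z\subset Y$ of dimension $k=n-2j+2$.
Apply~\eqref{eq:HR} to the pullback of $\gamma$, taking for $\varpi$ the pullback of $\omega$ plus a small K\"ahler form of $Y$.
Letting both perturbations tend to zero gives
\[
 \frac{u_{j+1}}{u_j}\le\frac{u_j}{u_{j-1}}+\frac{2p^2}{(k-2)(k-3)}\le\frac{u_j}{u_{j-1}}+\frac{8p^2}{n^2}\qquad(j+1\le n/4).
\]
Since $u_0=1$, every ratio in this range is at most $u_1+2p^2/n$.
\end{proof}

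\section{Large signature}\label{sec:large}

For matrices $\theta_1,\ldots,\theta_n\in\Hom(E,F)$, put
\[
 Q=\tr R_E^2+\tr R_F^2,\qquad
 J=\sum_{k,l,m}|\theta_k\theta_m^*\theta_l+\theta_l\theta_m^*\theta_k|^2 .
\]
The coefficients in the following identity depend on neither $n$ nor the signature.

\begin{proposition}\label{prop:identity}
For every equivariant holomorphic map $f:\B^n\to D_{p,q}$,
\[
 \av{|\nabla R_E|^2+|\nabla R_F|^2+J/2}=\av Q .
\]
\end{proposition}
\begin{proof}
The function $\sum_{k,l,m}\nabla_{\bar m}\tr(T_{kl}\theta_l^*\theta_m\theta_k^*)$ is a divergence, so its average is zero.
Differentiating $\theta_l^*$ gives $|\nabla R_E|^2$, and differentiating $\theta_k^*$ gives $|\nabla R_F|^2$.
The remaining term is $\sum(U_{kl\bar m},\theta_k\theta_m^*\theta_l)$, which equals $J/2-Q$ by~\eqref{eq:U}.
\end{proof}

Since $J$ has degree six in $\theta$ and $Q$ has degree four, this identity bounds the energy unless the two terms defining $J$ nearly cancel.
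They do so for the creation operators on an exterior algebra, but that example has exponentially large rank.
The next proposition, proved in Appendix~\ref{app}, limits the cancellation in rank $n+1$.

\begin{proposition}\label{prop:matrix}
Suppose that $\dim E+\dim F=N=n+1$ and $R_E,R_F\le n$.
Put $\ell=1+\log N$ and $\epsilon=10^{-3}$.
\begin{enumerate}
\item We have $Q^2\lesssim\ell^{15}n^2J$.
\item If $n$ is sufficiently large and $Q,J\le n^{2+\epsilon}$, then $e\le n^{3/2-\epsilon}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Propositions~\ref{prop:identity} and~\ref{prop:matrix}(1) give
\[
 \av Q^2\lesssim\ell^{15}n^2\av J\le2\ell^{15}n^2\av Q .
\]
Hence $\av Q,\av J\lesssim\ell^{15}n^2$.
Since $e^2\le pQ$ and $\lambda=\av e/n$, the first bound follows.
The subset of $X$ where $Q$ or $J$ exceeds $n^{2+\epsilon}$ has relative volume $\lesssim\ell^{15}n^{-\epsilon}$.
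By the Cauchy--Schwarz inequality and $e^2\le nQ$, it contributes $\lesssim\ell^{15}n^{3/2-\epsilon/2}$ to $\av e$.
On its complement, Proposition~\ref{prop:matrix}(2) applies.
Thus $\lambda\lesssim n^{1/2-\epsilon/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:prop} we have $|\chi(X)|\ge3$, so it suffices to prove $L^n\ge n^{cn}$ for sufficiently large $n$.

Suppose first that $\Gamma$ is arithmetic, with field of definition of degree $d$.
Use the Haar measure corresponding to volume one on the compact form.
The covolume of $\Gamma$ is then $L^n$, up to a factor at most $N$ arising from the center.
The results of \cite{Prasad,BP}, in the form given in \cite[Sections~2 and~3.3]{Bel}, bound this covolume below by
\[
 \frac1{200}\Bigl(N^{-3}\prod_{j=1}^n\frac{j!}{(2\pi)^{j+1}}\Bigr)^d .
\]
For large $n$, this exceeds $n^{n^2/4}$.

Suppose now that $\Gamma$ is nonarithmetic, and take $f$ as in Proposition~\ref{prop:conj}.
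By Lemma~\ref{lem:u1}, there is an absolute $\eta>0$ such that $u_1+2p^2/n\le n^{-1/10}$ whenever $p\le n^\eta$ and $n$ is large.
In that case put $j=\lfloor n/4\rfloor$.
The number $u_jL^n$ is positive and belongs to $N^{-1}\mathbb Z$.
Lemma~\ref{lem:KT} therefore gives
\[
 L^n\ge N^{-1}n^{j/10}.
\]

If $p>n^\eta$, put
\[
 a=\min(p,\lfloor\sqrt n\rfloor),\qquad b=\lfloor n/a\rfloor,\qquad m=ab,\qquad \kappa=(b^a).
\]
Then $2\le a\le b\le q$ and $n/2\le m\le n$.
Every hook of $\kappa$ has length at most $2b$, so $d_\kappa\ge m!/(2b)^m\ge(a/6)^m$.
In the expansion $c_1^m=\sum_\nu d_\nu s_\nu$, every term is nonnegative by Lemma~\ref{lem:schur}.
Proposition~\ref{prop:conj} and the Khovanskii--Teissier inequalities for the nef classes $c_1(E)$ and $L$ \cite[Section~1.6]{Laz} give
\[
 N^{-1}(a/6)^m\le d_\kappa\,s_\kappa(E)\cdot L^{n-m}\le c_1(E)^m\cdot L^{n-m}\le\lambda^mL^n .
\]
Apply the first bound of Theorem~\ref{thm:large} if $p\le\sqrt n$, and the second otherwise.
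In both cases $a/(6\lambda)\ge n^{c'}$ for an absolute $c'>0$ and large $n$.
Hence $L^n\ge N^{-1}n^{c'n/2}$.
\end{proof}

\appendix
\section{Commutators that are nearly central}\label{app}

This appendix proves Proposition~\ref{prop:matrix}; its auxiliary notation is independent of Section~\ref{sec:small}.
Regard the $\theta_k$ as operators on $E\oplus F$.
Let $M_1,\ldots,M_{2n}$ be the Hermitian operators $(\theta_k+\theta_k^*)/\sqrt2$ and $i(\theta_k-\theta_k^*)/\sqrt2$, and put
\[
 Y_{ab}=i[M_a,M_b],\quad R=\sum_aM_a^2,\quad W=\sum_{a,b}Y_{ab}^2,\quad
 \mathcal D(K)^2=\sum_a|[K,M_a]|^2 .
\]
Direct expansion gives
\[
 R=R_E\oplus R_F,\qquad \tr W=2Q,\qquad \sum_{a,b}\mathcal D(Y_{ab})^2=4J .
\]
For a Hermitian operator $H$ and a Lipschitz function $\varphi$, computation in an eigenbasis gives
\begin{equation}\label{eq:lip}
 |[\varphi(H),K]|\le\operatorname{Lip}(\varphi)\,|[H,K]| .
\end{equation}
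Put $\psi(t)=t/(1+t^2)$.
Then $|\psi|\le1/2$, $\operatorname{Lip}(\psi)=1$, and $t\psi(t)\ge\psi(t)^2\ge t^2-2t^4$.

Let $H=\sum g_{ab}Y_{ab}$, where the real random variables $g_{ab}$ are orthonormal in $L^2$.
Fix $s>0$, put $O=\psi(H/s)$, and let $O'$ be an independent copy of $O$.
Then
\begin{equation}\label{eq:DO}
 \E H^2=W,\qquad \E\,\mathcal D(O)^2\le4J/s^2 .
\end{equation}

\subsection{An entropy argument}

If independent copies of $O$ nearly commute, then conditioning on a few of them makes the next one nearly scalar.
A commutator, however, has small trace against an operator that nearly commutes with its factors.
The following lemma makes this conflict quantitative.

\begin{lemma}\label{lem:entropy}
Let $0\le P\le1$ be a nonzero operator, put $\mu=\tr P^2$, and let $x>0$ and $A\ge\max(2,\log N)$.
Assume that $\E|OP|^2\ge\mu/A$, and that
\begin{equation}\label{eq:hyp}
 \tr(\varrho W)\le s^2\mu,\quad \tr(\varrho R)\le x\mu
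 \qquad\text{whenever }0\le\varrho\le1,\ \tr\varrho=\mu .
\end{equation}
Define $\delta\ge0$ by
\[
 \mu\delta^2=\E|[O,O']|^2+\E|[O,P]|^2+\frac x{s^2}\bigl(\E\,\mathcal D(O)^2+\mathcal D(P)^2\bigr).
\]
Then $\delta\gtrsim A^{-7}$.
\end{lemma}
\begin{proof}
Put $m=\lceil2^{13}A^5\rceil$ and $k_\pm(t)=\sqrt{(1\pm t)/2}$.
Take independent copies $O_1,\ldots,O_m$ of $O$.
For $0\le j\le m$ and signs $\varepsilon_1,\ldots,\varepsilon_j$, put
\[
 K=k_{\varepsilon_j}(O_j)\cdots k_{\varepsilon_1}(O_1)P .
\]
Since $k_+^2+k_-^2=1$, we have $\sum_\varepsilon K^*K=P^2$, and $\varrho=\sum_\varepsilon KK^*$ satisfies the conditions in~\eqref{eq:hyp}.
Write $\mathbf E=\mu^{-1}\E\sum_\varepsilon$, so that $\mathbf E|K|^2=1$.
For every operator $C$, the Leibniz rule, the identity $k_+^2+k_-^2=1$, and~\eqref{eq:lip} give
\[
 \Bigl(\sum_\varepsilon|[K,C]|^2\Bigr)^{1/2}\le|[P,C]|+\sum_{i\le j}|[O_i,C]| .
\]
Here we used that $k_\pm$ have Lipschitz constant $1/2$ on $[-1/2,1/2]$.
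For $j<m$, write $O=O_{j+1}=\psi(H/s)$, which is independent of $K$.
Then
\begin{equation}\label{eq:comm}
 \mathbf E|[K,O]|^2\le m^2\delta^2,\qquad \mathbf E\,\mathcal D(K)^2\le m^2\delta^2s^2/x .
\end{equation}

Put $t=\tr(K^*OK)/|K|^2$, so that $|t|\le1/2$.
The density matrix $\sigma=K^*K/|K|^2$ is the average, with weights $w_\pm=(1\pm t)/2$, of the two density matrices $\sigma_\pm$ of step $j+1$.
Moreover,
\[
 w_\pm(\sigma_\pm-\sigma)=\pm K^*(O-t)K/(2|K|^2).
\]
Let $\mathcal S$ be the von Neumann entropy and $\|\cdot\|_1$ the trace norm.
The difference $\mathcal S(\sigma)-\sum w_\pm\mathcal S(\sigma_\pm)$ is the average relative entropy of $\sigma_\pm$ with respect to $\sigma$.
By the quantum Pinsker inequality \cite[Chapter~5]{Watrous}, it is at least
\[
 \tfrac12\sum w_\pm\|\sigma_\pm-\sigma\|_1^2\ge\|K^*(O-t)K\|_1^2/(2|K|^4).
\]
At every step, $\mathbf E(|K|^2\mathcal S(\sigma))$ lies in $[0,\log N]$.
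Hence there is $j<m$ with
\[
 \mathbf E\|K^*(O-t)K\|_1\le\sqrt{2A/m}\le(64A^2)^{-1}.
\]
Fix this $j$.
Since $\tr(K^*(O-t)K)=0$,
\[
 |(O-t)K|^2=\tr(K^*(O-t)KO)+\tr(K^*(O-t)[O,K]).
\]
By~\eqref{eq:comm},
\begin{equation}\label{eq:v}
 v:=\mathbf E|(O-t)K|^2\le(64A^2)^{-1}+m\delta .
\end{equation}

Next, $\tr(K^*[M_a,M_b]K)=\tr([KK^*,M_a]M_b)$ has absolute value at most $2|[K,M_a]|\,|M_bK|$.
Averaging first over $H$, and then using \eqref{eq:hyp} and~\eqref{eq:comm}, gives
\[
 \mathbf E|\tr(K^*HK)|\le2\,\mathbf E\bigl(\mathcal D(K)\tr(K^*RK)^{1/2}\bigr)\le2m\delta s .
\]
Also $\mathbf E|HK|^2\le s^2$ by~\eqref{eq:hyp}.
Since $sO^2\le OH=tH+(O-t)H$, we obtain
\[
 \mathbf E|OK|^2\le m\delta+\sqrt v .
\]
On the other hand, $\mathbf E|KO|^2=\mu^{-1}\E|PO|^2\ge1/A$, so~\eqref{eq:comm} gives
\[
 (\mathbf E|OK|^2)^{1/2}\ge A^{-1/2}-m\delta .
\]
If $m\delta\le(64A^2)^{-1}$, these two inequalities contradict~\eqref{eq:v}.
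Thus $\delta>(64A^2m)^{-1}$.
\end{proof}

\subsection{Gaussian combinations of commutators}

\begin{proof}[Proof of Proposition~\ref{prop:matrix}(1)]
We may assume that $Q>0$.
Take the $g_{ab}$ to be independent standard Gaussian variables.
Wick's formula gives $\E\tr H^4\le3\tr W^2$.
Let $\tau_1\ge\tau_2\ge\cdots$ be the eigenvalues of $W^{1/2}$, choose $j$ maximizing $j\tau_j^4$, and put $\tau=\tau_j$.
Let $P=\varphi(W^{1/2}/\tau)$, where $\varphi$ is zero on $[0,1/2]$, one on $[1,\infty)$, and linear in between.
Then $\mu\ge j$, and summing the inequalities $\tau_i^4\le j\tau^4/i$ gives
\[
 \tr W^2\le\ell\tau^4\mu .
\]
Also $\tr(P^2W)\ge\tau^2\mu/4$.
Put $s^2=48\ell\tau^2$.
The inequality $\psi(t)^2\ge t^2-2t^4$ gives
\[
 \E|OP|^2\ge\frac{\tau^2\mu}{4s^2}-\frac{6\ell\tau^4\mu}{s^4}=\frac\mu{384\ell}.
\]
Condition~\eqref{eq:hyp} holds with $x=n$, since $\tr(\varrho W)\le\sqrt\mu\,|W|\le s^2\mu$.
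Thus Lemma~\ref{lem:entropy} applies with $A=384\ell$.

Let $\mathbf Y$ be the column with entries $Y_{ab}$.
The absolute value of $\left(\begin{smallmatrix}0&\mathbf Y^*\\ \mathbf Y&0\end{smallmatrix}\right)$ is block diagonal, with first block $W^{1/2}$.
Apply~\eqref{eq:lip} to this operator and to the block diagonal operator with all blocks $M_a$.
This gives $\mathcal D(W^{1/2})^2\le8J$, and then $\mathcal D(P)^2\le32J/\tau^2$.
For every fixed operator $C$, the Jacobi identity and $R\le n$ give
\[
 \E|[O,C]|^2\le s^{-2}\sum_{a,b}|[Y_{ab},C]|^2\le16ns^{-2}\mathcal D(C)^2 .
\]
Taking $C=P$ and $C=O'$, and using~\eqref{eq:DO}, we get $\mu\delta^2\lesssim nJ/\tau^4$.
Lemma~\ref{lem:entropy} now gives $\tau^4\mu\lesssim\ell^{14}nJ$.
Therefore $4Q^2\le N\tr W^2\lesssim\ell^{15}n^2J$.
\end{proof}

\subsection{Commutators of Gaussian combinations}

\begin{proof}[Proof of Proposition~\ref{prop:matrix}(2)]
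Suppose that $Q,J\le n^{2+\epsilon}$ and $e>n^{3/2-\epsilon}$.
Let $M=\sum g_aM_a$ with independent standard Gaussian coefficients, let $M'$ be an independent copy, and take $H=i[M,M']$.
The coefficients $g_ag_b'$ are orthonormal, as required.
Take $P=1$, $\mu=N$, and $s=n^{1/2+4\epsilon}$.

We have $M=Z+Z^*$, where $Z$ is a standard complex Gaussian combination of the $\theta_k$.
Thus $\E|Z|^2=e$ and $\E\tr(Z^*Z)^2=Q$.
For $y>0$, let $Z_y$ be obtained from $Z$ by replacing each singular value by its minimum with $\sqrt y$.
Then $M_{(y)}=Z_y+Z_y^*$ is a $1$-Lipschitz function of $M$, and
\begin{equation}\label{eq:clip}
 \E|Z_y|^2\ge e-Q/y,\qquad \E\rank(M-M_{(y)})\le2Q/y^2 .
\end{equation}

First take $y=2Q/e\le2n^{1/2+2\epsilon}$.
Independence gives
\[
 \E|Z_yZ_y'^*|^2=\tr\bigl((\E Z_y^*Z_y)^2\bigr)\ge e^2/(4N),\qquad \|Z_yZ_y'^*\|_\op\le y .
\]
The expected number of singular values of $Z_yZ_y'^*$ that are at least $t=e/(4N)$ is therefore at least $3e^2/(16Ny^2)\gtrsim n^{1-6\epsilon}$.
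The same holds for $ZZ'^*$, because $Z_y$ is obtained from $Z$ by left multiplication by a contraction.
The block of $H$ on $F$ is $-2\operatorname{Im}(ZZ'^*)$, and the Hermitian operators $\operatorname{Re}(ZZ'^*)$ and $\operatorname{Im}(ZZ'^*)$ have the same distribution.
By Weyl's inequalities, the expected number of eigenvalues of $H$ of absolute value at least $t$ is $\gtrsim n^{1-6\epsilon}$.
The expected number of absolute value greater than $s$ is at most $2Q/s^2\le2n^{1-7\epsilon}$.
Since $t/s\gtrsim n^{-5\epsilon}$, for large $n$ we obtain
\[
 \E|O|^2\gtrsim n^{1-16\epsilon}.
\]
In~\eqref{eq:hyp} we must have $\varrho=1$, so that condition holds with $x=2e/N\le2n^{1/2+\epsilon/2}$.
Lemma~\ref{lem:entropy} gives
\begin{equation}\label{eq:deltalow}
 \delta^2\gtrsim n^{-224\epsilon}.
\end{equation}

Now take $y=n^{2/3}$.
Let $\widetilde O'$ be obtained from $O'$ by replacing both Gaussian operators in its definition by their truncations at $\sqrt y$.
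These have operator norm at most $\sqrt y$.
The Jacobi identity, \eqref{eq:lip}, and~\eqref{eq:DO} give
\[
 \E|[O,\widetilde O']|^2\lesssim ys^{-2}\,\E\,\mathcal D(O)^2\lesssim yJ/s^4\le y .
\]
Since $2\psi(t)=(t+i)^{-1}+(t-i)^{-1}$, the resolvent identity and~\eqref{eq:clip} give $\E\rank(O'-\widetilde O')\lesssim Q/y^2$.
This difference has operator norm at most one.
Consequently
\[
 N\delta^2\lesssim y+Q/y^2+xJ/s^4\lesssim n^{2/3+\epsilon}.
\]
For large $n$ this contradicts~\eqref{eq:deltalow}, because $225\epsilon<1/3$.
\end{proof}

\end{document}
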